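\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\newtheorem{method}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
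\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bze}{\boldsymbol{\zeta}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gap}{Gap}

\title{The Scalar Query Complexity of Matrix Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many numbers an algorithm must learn about a matrix $A$ in order to solve $\max_{\bw\in\W}\min_{\bp\in\Delta}\bp^\top A\bw$, where $\W$ is a simplex (zero-sum games) or a Euclidean ball (linear separation). The optimal number of matrix-vector products is known to be $\tilde\Theta(\epsilon^{-2/3})$, which for an $n\times n$ matrix amounts to about $n\epsilon^{-2/3}$ numbers. We show that polynomially fewer suffice. A randomized algorithm that only evaluates the scalar payoff $\bp^\top A\bw$ finds an $\epsilon$-suboptimal solution after $\tilde O(n+\sqrt n/\epsilon)$ evaluations. Thus, down to accuracy $n^{-1/2}$, finding a solution takes no more queries than checking one, up to logarithmic factors. We also prove a lower bound of $\tilde\Omega(\min\{n^2,\,n+\sqrt n/\epsilon\})$ against arbitrary adaptive linear measurements. Together, these results determine the zeroth-order complexity of both problems, for square matrices, at every accuracy. The algorithm is a form of mirror descent that is anchored at all dyadic time scales, which makes its iterates cheap to track.
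\end{abstract}

\section{Introduction}

Let $A\in\R^{n\times d}$, let $\Delta^{n-1}$ be the probability simplex in $\R^n$, and consider the matrix game
\begin{equation}\label{eq:game}
\gamma_A~:=~\max_{\bw\in\W}\min_{\bp\in\Delta^{n-1}}\bp^\top A\bw~=~\max_{\bw\in\W}\min_{l\in[n]}(A\bw)_l~.
\end{equation}
A point $\bw\in\W$ is \emph{$\epsilon$-suboptimal} if $\min_l(A\bw)_l\ge\gamma_A-\epsilon$. We treat the two best-known instances of this problem.
\begin{enumerate}
\item \textbf{Nash equilibria:} $\W=\Delta^{d-1}$, and the entries of $A$ lie in $[-1,1]$. A solution is a near-optimal mixed strategy in a zero-sum game.
\item \textbf{Linear separability:} $\W$ is the Euclidean unit ball, and the rows of $A$ have Euclidean norm at most $1$. A solution is a linear classifier of near-maximal margin.
\end{enumerate}

Classical methods solve both problems with $\tilde O(1/\epsilon)$ matrix-vector products \cite{Nem04,Nes05}. Kornowski and Shamir \cite{KS} asked how much access to $A$ is inherently needed, and proved that deterministic algorithms require $\tilde\Omega(\epsilon^{-2/3})$ products. Karmarkar, O'Carroll and Sidford \cite{KOS} gave a matching algorithm. Wu and Fang \cite{WF} extended the lower bound to randomized algorithms that return a pair with small duality gap.

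These results count a whole vector as one query, so they do not determine how much \emph{information} about $A$ is needed. With $N:=n+d$, the algorithm of \cite{KOS} receives $\tilde O(N\epsilon^{-2/3})$ numbers, and algorithms that sample entries receive $\tilde O(N\epsilon^{-2})$ \cite{GK,CHW}. In both cases the dimension is multiplied by an iteration count. One might expect this to be unavoidable, as it is for smooth convex minimization in Euclidean space \cite{Dorn}. We show that for (\ref{eq:game}) it can be avoided, and we identify the correct rate.

\paragraph{Our contributions.} All of the following hold for both choices of $\W$.
\begin{itemize}
\item \textbf{An algorithm with scalar queries (Theorem~\ref{thm:upper}):} An $\epsilon$-suboptimal solution can be found from
\[
\tilde O\big(N+\sqrt N/\epsilon\big)~\le~\tilde O\big(N+\epsilon^{-2}\big)
\]
evaluations of the payoff $\bp^\top A\bw$. For $\epsilon\ge N^{-1/2}$, this is as many numbers as polylogarithmically many matrix-vector products would return. For square matrices it improves on $N\epsilon^{-2/3}$ throughout the range $N^{-3/2}\ll\epsilon\ll1$.

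\item \textbf{A matching lower bound (Theorem~\ref{thm:lower}):} Let $k=\min\{n,d\}$. Every randomized algorithm needs $\tilde\Omega(N+\min\{k^2,\sqrt k/\epsilon\})$ queries, even if it may evaluate arbitrary linear functions of $A$ exactly. Hence the complexity of $n\times n$ games is
\[
\tilde\Theta(n)\ \text{ if }\ \epsilon\ge n^{-1/2},\qquad
\tilde\Theta(\sqrt n/\epsilon)\ \text{ if }\ n^{-3/2}\le\epsilon\le n^{-1/2},\qquad
\tilde\Theta(n^2)\ \text{ if }\ \epsilon\le n^{-3/2}.
\]
For matrices of any shape, it is $\tilde\Theta(N)$ in the high-dimensional regime $N\ge\epsilon^{-2}$.

\item \textbf{Consequences (Section~\ref{sec:apps}):} A separator for $n$ points with margin $\gamma$ can be found with $\tilde O(n+\gamma^{-2})$ scalar queries, in any dimension. A game whose matrix is split additively among several machines can be solved with $\tilde O(N+\sqrt N/\epsilon)$ bits of communication per machine.
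\end{itemize}

\section{Preliminaries}

\paragraph{Notation.} Vectors are bold, $\be_i$ is a standard basis vector, $\one$ is the all-ones vector and $\Id$ is the identity matrix. We assume $n,d\ge2$ and $0<\epsilon\le1/10$, and set $N=n+d$ and $\Lambda=\log(N/\epsilon)$. Tildes hide powers of $\Lambda$. The letters $c,C$ denote positive universal constants. A matrix is \emph{admissible} if it satisfies the normalization given above for the domain $\W$.

\paragraph{Oracle complexity.} An algorithm may use randomness and may choose each query based on earlier responses. It \emph{solves} the game with $q$ queries if it never makes more than $q$ queries and, for every admissible $A$, returns an $\epsilon$-suboptimal point with probability at least $2/3$. An algorithm for $n\times d$ matrices also handles smaller ones: duplicate rows, and either duplicate columns (for the simplex) or add zero columns (for the ball).

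\paragraph{Two standard facts.} First, suppose that a deterministic procedure makes adaptive linear measurements of a standard real or complex Gaussian vector. By Gram--Schmidt, we may take the measured directions to be orthonormal. The responses are then independent standard Gaussians. Given the responses, the component orthogonal to the measured directions is a standard Gaussian on that subspace. Both claims follow by induction from rotation invariance, and we refer to them as \emph{Gaussian conditioning}.

Second, martingale differences $\bx_t\in\R^N$ satisfy (see \cite{JN})
\begin{equation}\label{eq:mart}
\E\Big\|\sum_t\bx_t\Big\|_\infty^2\le C\log(2N)\sum_t\E\|\bx_t\|_\infty^2~.
\end{equation}

\section{Oracle models}

The two-sided oracle of \cite{KS} returns the pair $(A\bw,A^\top\bp)$, which is the gradient of the payoff. Our algorithm uses only the value.

\begin{definition}[Payoff oracle]
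On input $\bp\in\Delta^{n-1}$ and $\bw\in\W$, the oracle returns $\bp^\top A\bw$.
\end{definition}

By splitting vectors into positive and negative parts and rescaling, four such queries give $\bx^\top A\by$ for arbitrary $\bx,\by$. We use this freely. It makes the oracle equivalent to the vector-matrix-vector model of \cite{RWZ}. The value $\min_l(A\bw)_l$ of a candidate solution can be checked with $n$ queries. Our lower bound allows a stronger oracle.

\begin{definition}[Measurement oracle]
On input $M\in\R^{n\times d}$, the oracle returns $\ip{M,A}=\sum_{l,j}M_{lj}A_{lj}$.
\end{definition}

\subsection*{Additional related work}

\paragraph{Zeroth-order saddle-point methods.} Existing methods replace gradients by finite differences or random estimates, and pay a dimension factor on top of the iteration count; see for example \cite{Sad}. The closest lower bounds are due to Dorn et al.\ \cite{Dorn}. They show that smooth convex quadratics require $\Omega(d\min\{d,\epsilon^{-1/2}\})$ exact values. They deduce the same bound for bilinear problems over two Euclidean balls with bounded operator norm.

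\paragraph{Techniques.} Tracking slowly changing constraints with heavy-hitter sketches is central to the interior-point method of van den Brand, Lee, Sidford and Song \cite{BLSS}. Sketches were used to maintain matrix-vector products in games by \cite{CJJS}. We also use sampling from the difference between an iterate and a reference point \cite{CJST}, a mixture of entropy and a weak logarithmic barrier as in \cite{BCL}, and the reflected step of \cite{MT}. Several anchors of different ages appear in recursive regularization \cite{AZ,CL}. Our main algorithmic ingredient is an anchoring schedule that bounds the movement of the iterates at all time scales at once (Lemma~\ref{lem:energy}).

In the lower bound, the use of small singular values of a Gaussian matrix follows \cite{BHSW}, and the encoding of a linear system as a game is close to that of \cite{WF}. Those works rely on the structure of matrix-vector queries. We use a convexity property of the log-determinant instead.

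\section{Solving games with a payoff oracle}

\begin{theorem}\label{thm:upper}
For either domain, there is a randomized algorithm that makes $O\big(\Lambda^{15}(N+\sqrt N/\epsilon)\big)$ payoff queries and returns an $\epsilon$-suboptimal solution with probability at least $5/6$.
\end{theorem}

The dual iterate of stochastic mirror descent is linear in $A$, so one inner product with it costs only $O(1)$ queries. To take the next step, however, we must sample from the primal iterate, and for this we need to know all of its coordinates approximately. Coordinates that have changed can be located at a cost proportional to their number. The difficulty is that game dynamics oscillate, so each coordinate may change many times. We design dynamics in which the total number of significant changes is small.

\paragraph{Removing the normalization.} We pass to a program of the form $\min\{f(\bw):A\bw\ge b\one\}$, whose optimal value we denote by $f^*$.
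\begin{itemize}
\item[(S)] For the simplex, replace $A$ by $(A+3\cdot\one\one^\top)/4$, so that its entries and its value lie in $[1/2,1]$. Require $\bw\ge0$, and take $f(\bw)=\one^\top\bw$ and $b=1$. Then $f^*=1/\gamma_A$.
\item[(E)] For the ball, suppose for now that we know some $\lambda\in(\gamma_A/2,\gamma_A]$. Allow any $\bw\in\R^d$, and take $f(\bw)=\frac\lambda2\|\bw\|_2^2$ and $b=\lambda$. The minimizer has norm $\lambda/\gamma_A$.
\end{itemize}
The Lagrangian $\Lag(\bw,\bp)=f(\bw)+\bp^\top(b\one-A\bw)$, with $\bp\ge0$, has a saddle point $\bz^*=(\bw^*,\bp^*)$.

Write $\bz=(\bw,\bp)\in\R^N$. Let $I$ be the set of coordinates that must be nonnegative and $J$ its complement. Thus $J$ is empty in case (S), and is the $\bw$-block in case (E). Put $\Z=\{\bz:\bz_I\ge0\}$ and define
\[
\|\bz\|=\|\bz_I\|_1+\|\bz_J\|_2,\qquad
\|\bz\|_*=\max\{\|\bz_I\|_\infty,\|\bz_J\|_2\},\qquad
S\bz=(-A^\top\bp,\,A\bw).
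\]
These two norms are dual, and admissibility gives $\|S\bz\|_*\le\|\bz\|$. Moreover, $\|\bz^*\|\le4$. Indeed, in case (S) duality gives $\|\bw^*\|_1=\|\bp^*\|_1\le2$. In case (E), the condition $\lambda\bw^*=A^\top\bp^*$ and complementary slackness give $\|\bp^*\|_1=\|\bw^*\|_2^2\le1$.

Let $\psi(\bz)=f(\bw)-b\one^\top\bp$. Its gradient on $I$ is a constant vector $\bc$ with $\|\bc\|_\infty\le1$, and its gradient on $J$ is $\lambda\bz_J$. Define
\[
\Gap(\bz',\bz)=\Lag(\bw',\bp)-\Lag(\bw,\bp')=\ip{S\bz',\bz'-\bz}+\psi(\bz')-\psi(\bz).
\]
This is convex in $\bz'$, and $\Gap(\bz',\bz^*)\ge0$ for every $\bz'\in\Z$.

\paragraph{The regularizer.} We use entropy above the level $1/N$ and a logarithmic barrier below it:
\[
H(\bz)=\frac1N\sum_{i\in I}\theta(Nz_i)+\frac12\|\bz_J\|_2^2,\qquad
\theta(x)=\begin{cases}x\log x-x+1,&x\ge1,\\ x-1-\log x,&0<x\le1.\end{cases}
\]
Here $\theta''(x)=\max\{1/x,1/x^2\}$, and $\theta'$ is a bijection from $(0,\infty)$ to $\R$. Let $D(\bz,\bz')=H(\bz)-H(\bz')-\ip{\nabla H(\bz'),\bz-\bz'}$. We measure the change in a single coordinate by
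\[
\chi_i(\bz,\bz')=\log(z_i/z_i')\quad(i\in I),\qquad\qquad
\chi_i(\bz,\bz')=\sqrt N\,(z_i-z_i')\quad(i\in J).
\]
Two points are \emph{$\delta$-close} if $|\chi_i|\le\delta$ for all $i$.

\begin{lemma}\label{lem:reg}
Let $\bz,\bz'$ be positive on $I$, and let $R,T\ge1$.
\begin{itemize}
\item[(a)] If $\|\bz\|,\|\bz'\|\le R$, then $D(\bz,\bz')\ge\|\bz-\bz'\|^2/(4R)$.
\item[(b)] $D(\bz,\bz')\ge\frac1{3N}\sum_i\min\{1,\chi_i(\bz,\bz')^2\}$.
\item[(c)] If $\|\bz\|\le6$ and $z_i\ge1/(NT)$ for all $i\in I$, then $H(\bz)\le6\log(6N)+\log T+18$.
\end{itemize}
\end{lemma}

Part (b) is the reason for the barrier. Changing a coordinate by a constant factor costs $\Omega(1/N)$ in divergence, however small that coordinate is.

\paragraph{The algorithm.} Let $B=C_0\Lambda^2$ for a large constant $C_0$. Let $L$ be the least integer for which $T:=2^L-1$ is at least $B^4\sqrt N/\epsilon$, and set
\begin{equation}\label{eq:params}
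\eta=\frac{B}{\epsilon T},\qquad\delta=\min\Big\{\frac12,\frac{\epsilon\sqrt T}{B^4}\Big\},
\qquad\text{so that}\qquad\eta\le B^{-3},\quad\eta\delta\sqrt T\le B^{-3}.
\end{equation}
The \emph{anchors} of a time $t\ge1$ are the times $t-2^j$, for all $j\ge0$ such that $2^j$ divides $t$. The earliest anchor is the \emph{parent} $\pi(t)$. It is obtained by deleting the lowest $1$ in the binary expansion of $t$.

The iterates $\bz_t$ and their duals $\bu_t=\nabla H(\bz_t)$ are kept implicitly. Only approximations $\tilde\bz_t$ are stored explicitly.

\begin{method}\label{alg}
Start from $\bu_0=0$, and put $\bz_{-1}=\tilde\bz_{-1}=\tilde\bz_0=\bz_0$. For $t=1,\dots,T$:
\begin{enumerate}
\item Draw fresh estimates $\hat\bz$ of $\bz_{t-1}$ and $\hat\bz'$ of $\bz_{t-2}$ by Lemma~\ref{lem:est}. Let $\bg_t=S(2\hat\bz-\hat\bz')$.
\item Define $\bu_t$, and hence $\bz_t$, by
\begin{equation}\label{eq:update}
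\sum_{j:\,2^j\mid t}(\bu_{t-2^j}-\bu_t)=\eta\big(\bg_t+\nabla\psi(\bz_t)\big).
\end{equation}
\item Obtain $\tilde\bz_t$ from $\tilde\bz_{\pi(t)}$ by Lemma~\ref{lem:track}.
\end{enumerate}
\end{method}

If $t$ has $\nu$ anchors, then (\ref{eq:update}) reads
\begin{equation}\label{eq:explicit}
\bu_{t,I}=\frac{\sum_j\bu_{t-2^j,I}-\eta(\bg_{t,I}+\bc)}{\nu},\qquad
\bu_{t,J}=\frac{\sum_j\bu_{t-2^j,J}-\eta\bg_{t,J}}{\nu+\eta\lambda}.
\end{equation}
We never evaluate $\bg_t$. By induction, $\bu_t=(A^\top\bx_t,A\by_t)+\ba_t$ for vectors $\bx_t,\by_t,\ba_t$ known to the algorithm. Hence \emph{any inner product with $\bu_t$, and any single coordinate of $\bz_t$, costs $O(1)$ queries}.

The anchors add a negative term to the usual regret bound for each time scale. Define the total movement
\[
\En_s=\sum_{t\le s}\ \sum_{j:\,2^j\mid t}D(\bz_t,\bz_{t-2^j}).
\]

\begin{lemma}[Movement at all scales]\label{lem:energy}
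For arbitrary vectors $\bg_t$, every $s\le T$ and every $\bz$ that is positive on $I$,
\[
\eta\sum_{t\le s}\big(\ip{\bg_t,\bz_t-\bz}+\psi(\bz_t)-\psi(\bz)\big)+\En_s+D(\bz,\bz_s)\le L\,H(\bz).
\]
\end{lemma}

A large movement would therefore force a very negative regret. This cannot happen in a zero-sum game, where the two players' regrets against a saddle point have a nonnegative sum. The next two lemmas turn the resulting movement bound into a query bound.

\begin{lemma}[Tracking]\label{lem:track}
Step 3 can be implemented so that, given the past, it is \emph{faulty} with probability at most $1/(100T)$, and the following holds. If no step up to time $t$ is faulty, then $\tilde\bz_t$ is $\delta$-close to $\bz_t$, and Step 3 at time $t$ uses
\[
O\Big(\Lambda^2\big(1+NL^2\delta^{-2}D(\bz_t,\bz_{\pi(t)})\big)\Big)\quad\text{queries.}
\]
\end{lemma}

\begin{lemma}[Estimation]\label{lem:est}
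From $\tilde\bz_t$ and $O(1)$ queries one can draw an explicit random vector $\hat\bz$ with the following property. If $\tilde\bz_t$ is $\delta$-close to $\bz_t$ and $\|\bz_t\|\le B$, then
\[
\E\hat\bz=\bz_t,\qquad\hat\bz_I>0,\qquad\|\hat\bz_I-\bz_{t,I}\|_1\le7\delta B,\qquad
\E\|S(\hat\bz-\bz_t)\|_*^2\le C\delta^2B^2.
\]
\end{lemma}

It remains to show that the sampling noise does not spoil the movement bound.

\begin{proposition}[The iterates are stable and accurate]\label{prop:stable}
With probability at least $0.9$, no step is faulty, $\|\bz_t\|\le B$ for all $t\le T$, and $\En_T\le B$. On the same event, $\bar\bz=\frac1T\sum_{t=1}^T\bz_t$ satisfies $\Gap(\bar\bz,\bz)\le\epsilon$ for all $\bz\in\Z$ with $\|\bz\|\le5$.
\end{proposition}

These statements are proved in Section~\ref{sec:proofs}. Given them, the theorem follows.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We have $T=O(\Lambda^8\sqrt N/\epsilon)$, $L=O(\Lambda)$ and $\delta^{-2}\le4+B^4/(\epsilon\sqrt N)$. On the event of Proposition~\ref{prop:stable}, the number of queries is therefore
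\[
O\big(\Lambda^2(T+NL^2\delta^{-2}B)\big)=O\big(\Lambda^6N+\Lambda^{14}\sqrt N/\epsilon\big).
\]
We abort any run that exceeds this budget.

Write $\bar\bz=(\bar\bw,\bar\bp)$. The saddle-point property and the feasibility of $\bw^*$ give, respectively,
\[
\Gap\big(\bar\bz,(\bw^*,\bp^*+\be_l)\big)\ge b-(A\bar\bw)_l,\qquad
\Gap\big(\bar\bz,(\bw^*,0)\big)\ge f(\bar\bw)-f^*.
\]
Hence $A\bar\bw\ge(b-\epsilon)\one$ and $f(\bar\bw)\le f^*+\epsilon$.

In case (S), draw one fresh estimate of each $\bz_t$, and let $\hat\bw>0$ be the average of their $\bw$-blocks. By (\ref{eq:mart}), both $\|A(\hat\bw-\bar\bw)\|_\infty$ and $|\one^\top(\hat\bw-\bar\bw)|$ have second moment at most $C\Lambda\delta^2B^2/T\le C\Lambda B^{-6}\epsilon^2$. So both are at most $\epsilon$ with probability $0.99$. The strategy $\hat\bw/\one^\top\hat\bw$ then has value at least
\[
\frac{1-2\epsilon}{1/\gamma_A+2\epsilon}\ge\gamma_A-4\epsilon,
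\]
and is $16\epsilon$-suboptimal for the original matrix.

In case (E), $\bar\bw$ is an average of the vectors $\bu_{t,J}$, so we can read it with $O(d)$ queries. Suppose $\gamma_A\ge10\epsilon$. Since $\lambda>\gamma_A/2$, the two bounds above give
\[
A\bar\bw\ge\lambda(1-2\epsilon/\gamma_A)\one,\qquad
\|\bar\bw\|_2\le(\lambda/\gamma_A)(1+8\epsilon/\gamma_A).
\]
Thus $\bar\bw/\|\bar\bw\|_2$ has margin at least $\gamma_A-10\epsilon$. If $\gamma_A<10\epsilon$, the zero vector has this property. We run the algorithm for every $\lambda=2^{-j}\in[\epsilon,1]$, evaluate each candidate with $O(n)$ queries, and return the best one, including zero among them.

Replacing $\epsilon$ by $\epsilon/16$ completes the proof.
\end{proof}

\section{A lower bound with a measurement oracle}

\begin{theorem}\label{thm:lower}
Let $k=\min\{n,d\}$. For either domain, any algorithm that solves the game with $q$ measurement queries satisfies
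\[
q~\ge~\frac{c}{\log^6N}\Big(N+\min\Big\{k^2,\frac{\sqrt k}{\epsilon}\Big\}\Big).
\]
\end{theorem}

The first term follows from standard arguments in adaptive sensing \cite{ACD}.

\begin{lemma}\label{lem:linear}
In the setting of Theorem~\ref{thm:lower}, $q\ge cN/\log N$.
\end{lemma}

For the second term, we use the game solver to find the smallest singular vectors of a random matrix. Let $G\in\mathbb C^{m\times m}$ have independent complex Gaussian entries of variance $1/m$. For $0<\rho\le1/10$, let
\[
X=\rho\,(G^*G+\rho^2\Id)^{-1}.
\]
A \emph{subspace finder} is a randomized procedure that makes adaptive real-linear measurements of $G$ and outputs an orthogonal projection $P$ on $\mathbb C^m$. We require that it measure every coordinate of $G\bv$ for all $\bv$ in some basis of the range of $P$. When $\rho$ is tiny, $\tr((\Id-P)X)$ is large only if $P$ misses a direction with a very small singular value.

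\begin{proposition}[Small singular vectors are hard to find]\label{prop:core}
Every subspace finder that makes at most $m^2/40$ measurements satisfies $\E\big[(\tr((\Id-P)X))^2\big]\ge m^2/36$. Moreover, $\E[(\tr X)^2]\le m^2$.
\end{proposition}

To prove this, we scale the unobserved part of $G$ by a factor $e^s$. The expected regularized log-determinant is convex in $s$. It must increase quickly, because the observed part of $G$ is too small to account for the determinant. On the other hand, its derivative is controlled by the singular directions that $P$ misses.

\begin{lemma}[Games find small singular vectors]\label{lem:reduce}
Let $m=\lfloor k/10\rfloor$ be sufficiently large, let $\rho=m^{-5}$, and suppose that
\[
1\le\kappa\le\min\big\{5m,\ c/(\epsilon\sqrt{m\log m})\big\}.
\]
An algorithm that solves the game with $q$ queries yields a subspace finder that makes $O\big((q+m)(m/\kappa)\log^4m\big)$ measurements and satisfies $\E\big[(\tr((\Id-P)X))^2\big]<m^2/36$.
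\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
If $k$ is bounded by a constant, Lemma~\ref{lem:linear} suffices. Otherwise, let $\kappa$ equal the upper limit in Lemma~\ref{lem:reduce}. We claim that
\[
q+m\ge c\,m\kappa/\log^4m.
\]
This is trivial if $\kappa<1$. If $\kappa\ge1$, it holds because the subspace finder must make more than $m^2/40$ measurements, by Proposition~\ref{prop:core}. Finally, Lemma~\ref{lem:linear} gives $q+m\le Cq\log N$, and supplies the first term of the bound.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Nash equilibria}

Applying Theorem~\ref{thm:upper} to $A$ and to $-A^\top$, with accuracy $\epsilon/2$, gives a pair of strategies with duality gap at most $\epsilon$. Conversely, such a pair contains an $\epsilon$-suboptimal $\bw$. Since $n^2$ queries reveal a square matrix entirely, we obtain the following.

\begin{corollary}
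Finding a pair with duality gap at most $\epsilon$ in an $n\times n$ zero-sum game has randomized query complexity $\tilde\Theta(\min\{n^2,\,n+\sqrt n/\epsilon\})$, under both the payoff oracle and the measurement oracle.
\end{corollary}

For example, at $\epsilon=n^{-1/2}$ our algorithm receives $\tilde O(n)$ numbers. By \cite{WF}, any algorithm that uses whole matrix-vector products receives $\tilde\Omega(n^{4/3})$.

\subsection{Linear separability}

If any positive margin is acceptable, the dependence on $d$ can be removed.

\begin{corollary}
Given $0<\gamma\le\gamma_A$, a vector $\bw$ with $A\bw>0$ can be found with probability $2/3$ using $(n+\gamma^{-2})\cdot\mathrm{polylog}(n/\gamma)$ payoff queries.
\end{corollary}

\begin{proof}
Let $\Gamma\in\R^{d\times d'}$ have independent $\mathcal N(0,1/d')$ entries, where $d'=\lceil C\gamma^{-2}\log n\rceil$. By the Johnson--Lindenstrauss lemma, with probability $0.99$ the matrix $A\Gamma/2$ is admissible and has margin at least $\gamma/8$. Apply Theorem~\ref{thm:upper} to it with accuracy $\gamma/16$, and multiply the output by $\Gamma$.
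\end{proof}

\subsection{Communication}

Protocols for distributed linear programming commonly assume that each row is held by a single machine \cite{VWW}. We can allow an arbitrary additive split, and in particular any partition of the entries.

\begin{corollary}
Suppose that $s$ machines with shared randomness hold matrices $A^{(1)},\dots,A^{(s)}\in[-1,1]^{n\times d}$ whose sum $A$ is admissible. They can find an $\epsilon$-suboptimal solution with probability $2/3$ while each broadcasts $(N+\sqrt N/\epsilon)\cdot\mathrm{polylog}(sN/\epsilon)$ bits.
\end{corollary}

\begin{proof}
Let $\Gamma$ be an $n\times d$ standard Gaussian matrix and $\sigma=\epsilon/(80N)$. With probability $0.99$ we have $\|\sigma\Gamma\|_F\le\epsilon/8$. In that case $A'=A/2+\sigma\Gamma$ is admissible, and an $\epsilon/4$-suboptimal point for $A'$ is $\epsilon$-suboptimal for $A$.

Consider the algorithm of Theorem~\ref{thm:upper} on $A'$, with its $q$ measurements $M_t$ orthonormalized. By Gaussian conditioning, the responses are $\ip{M_t,A}/2+\sigma\xi_t$ with independent standard Gaussians $\xi_t$. The machines simulate these responses. They draw $\xi_t$ from the shared randomness, and each broadcasts $\ip{M_t,A^{(i)}}\in[-N,N]$ to precision $\sigma/(100sq)$. Rounding changes the conditional law of each response by at most $1/(100q)$ in total variation. The success probability is thus at least $5/6-0.02$.
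\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:reg}}

For $i\in I$, the second derivative of $H$ in coordinate $i$ is $\max\{1/z_i,1/(Nz_i^2)\}$.

(a) By Cauchy--Schwarz, at every point of the segment between $\bz$ and $\bz'$,
\[
\bv^\top(\nabla^2H)\bv\ge\|\bv_I\|_1^2/R+\|\bv_J\|_2^2\ge\|\bv\|^2/(2R).
\]

(b) A coordinate $i\in I$ contributes at least the Bregman divergence of $-\frac1N\log z_i$, which equals $(e^{\chi_i}-1-\chi_i)/N$. For $|x|\le1$ we have $e^x-1-x\ge x^2/2+x^3/6\ge x^2/3$, and this function increases as $x$ moves away from zero. A coordinate in $J$ contributes exactly $\chi_i^2/(2N)$.

(c) Use $\theta(x)\le x\log x$ for $x\ge1$ and $\theta(x)\le\log(1/x)$ for $x\le1$.\qed

\subsection{Proof of Lemma~\ref{lem:energy}}

Take the inner product of (\ref{eq:update}) with $\bz_t-\bz$. Convexity of $\psi$ and the three-point identity for $D$ give
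\[
\eta\big(\ip{\bg_t,\bz_t-\bz}+\psi(\bz_t)-\psi(\bz)\big)\le
\sum_{j:\,2^j\mid t}\big(D(\bz,\bz_{t-2^j})-D(\bz,\bz_t)-D(\bz_t,\bz_{t-2^j})\big).
\]
Sum over $t\le s$. For each fixed $j\in\{0,\dots,L-1\}$, the first two terms telescope along the multiples of $2^j$ to
\[
D(\bz,\bz_0)-D\big(\bz,\bz_{2^j\lfloor s/2^j\rfloor}\big).
\]
Now use $D(\bz,\bz_0)=H(\bz)$, and keep the subtracted term only for $j=0$.\qed

\subsection{Proof of Lemma~\ref{lem:track}}

Define a vector $\bv$ by $v_i=\omega_i(u_{t,i}-u_{\pi(t),i})$, where
\[
\omega_i=\min\{1,N\tilde z_{\pi(t),i}\}\quad(i\in I),\qquad\omega_i=\sqrt N\quad(i\in J).
\]
The weights are known, so an inner product with $\bv$ costs $O(1)$ queries. Let $\tau=\delta/(3L)$.

We search a balanced binary tree whose leaves are the $N$ coordinates, starting at the root. At a node with leaf set $U$, estimate $\|\bv_U\|_2^2$ by averaging $O(\Lambda)$ squared inner products with independent standard Gaussian vectors supported on $U$. Accept the node if the estimate is at least $\tau^2/2$, and in that case examine its children. For each accepted leaf $i$, read $z_{t,i}$ and set $\tilde z_{t,i}=z_{t,i}$. For all other $i$, set $\tilde z_{t,i}=\tilde z_{\pi(t),i}$.

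Call the step faulty if some estimate has relative error greater than $1/2$. By chi-squared concentration and a union bound over at most $2N$ nodes, this has probability at most $1/(100T)$. In a step that is not faulty, every leaf with $|v_i|\ge\tau$ is accepted. Every accepted node satisfies
\[
\sum_{i\in U}\min\{1,v_i^2\}\ge\min\{1,\|\bv_U\|_2^2\}\ge\tau^2/3.
\]
Nodes of equal depth are disjoint, so the number of queries is
\begin{equation}\label{eq:search}
O\Big(\Lambda^2\Big(1+\tau^{-2}\sum_i\min\{1,v_i^2\}\Big)\Big).
\end{equation}

Write $\chi_i=\chi_i(\bz_t,\bz_{\pi(t)})$. We claim that if $\tilde\bz_{\pi(t)}$ is $\delta$-close to $\bz_{\pi(t)}$, then
\begin{equation}\label{eq:compare}
\tfrac13\min\{1,|\chi_i|\}\le\min\{1,|v_i|\}\le3\min\{1,|\chi_i|\}.
\end{equation}
For $i\in J$ we have $v_i=\chi_i$. For $i\in I$, note that $\frac{d}{dx}\theta'(e^x)=1/\min\{1,e^x\}$, and that the logarithm of this derivative is $1$-Lipschitz. Integrating, and using $\delta\le1/2$, gives
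\[
e^{-1/2}\big(1-e^{-|\chi_i|}\big)\le|v_i|\le e^{1/2}\big(e^{|\chi_i|}-1\big),
\]
which implies (\ref{eq:compare}).

We now show by induction that $\tilde\bz_t$ is $(a\delta/L)$-close to $\bz_t$, where $a\le L$ is the number of ones in the binary expansion of $t$. Accepted coordinates have no error. Every other coordinate has $|v_i|<\tau$, so $|\chi_i|\le\delta/L$ by (\ref{eq:compare}). Its error therefore exceeds the error at the parent by at most $\delta/L$, and the parent has $a-1$ ones. This proves closeness. The query bound follows from (\ref{eq:search}), (\ref{eq:compare}) and Lemma~\ref{lem:reg}(b).\qed

\subsection{Proof of Lemma~\ref{lem:est}}

Omit the index $t$. Put $\ba=e^{-\delta}\tilde\bz_I$, so that $\ba\le\bz_I\le e^{2\delta}\ba$. Draw $i\in I$ with probability $a_i/\|\ba\|_1$, draw a standard Gaussian $\bxi\in\R^J$, and set
\[
\hat\bz_I=\ba+\|\ba\|_1\Big(\frac{z_i}{a_i}-1\Big)\be_i,\qquad
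\hat\bz_J=\tilde\bz_J+\ip{\bxi,\bz_J-\tilde\bz_J}\,\bxi.
\]
This takes $O(1)$ queries, since $\bz_J=\bu_J$. The estimate is unbiased and $\hat\bz_I\ge\ba>0$. Both $\hat\bz_I$ and $\bz_I$ lie within $\ell_1$ distance $(e^{2\delta}-1)B\le3.5\delta B$ of $\ba$, which gives the third claim.

In case (E), we also have $\|\bz_J-\tilde\bz_J\|_2\le\delta$. Therefore
\[
\|A(\hat\bz_J-\bz_J)\|_\infty\le\delta+\|A\bxi\|_\infty\,|\ip{\bxi,\bz_J-\tilde\bz_J}|.
\]
Since $\E\|A\bxi\|_\infty^4\le C\log^2N$, Cauchy--Schwarz bounds the second moment of the left side by $C\delta^2\log N\le C\delta^2B^2$. The last claim now follows from the third and from $\|S\bz\|_*\le\|\bz\|$.\qed

\subsection{Proof of Proposition~\ref{prop:stable}}

The constants $C$ in this proof do not depend on $C_0$. Let $s$ be the first time at which Step 3 is faulty or $\|\bz_s\|>B$, with $s=T$ if there is no such time. Put
\[
\bze_t=\bg_t-S(2\bz_{t-1}-\bz_{t-2}),\qquad\bh_t=\bz_t-\bz_{t-1}.
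\]

\paragraph{The noise.} The event $\{t\le s\}$ is determined before time $t$. On this event, Lemmas~\ref{lem:track} and~\ref{lem:est} show that $\bze_t$ has conditional mean zero, and that $\|\bze_t\|_*^2$ has conditional mean at most $C\delta^2B^2$. By (\ref{eq:params}), (\ref{eq:mart}) and orthogonality of martingale differences,
\[
\E\,\eta^2\sum_{t\le s}\|\bze_t\|_*^2\le\frac C{B^4},\qquad
\E\Big\|\eta\sum_{t\le s}\bze_t\Big\|_*^2\le\frac{C\Lambda}{B^4},\qquad
\E\Big(\eta\sum_{t\le s}\ip{\bze_t,\bz_{t-1}}\Big)^2\le\frac C{B^2}.
\]
By Markov's inequality, for large $C_0$ the following holds with probability at least $0.9$: no step is faulty, and
\begin{equation}\label{eq:noise}
\eta^2\sum_{t\le s}\|\bze_t\|_*^2\le B^{-2},\qquad
\Big\|\eta\sum_{t\le s}\bze_t\Big\|_*\le1,\qquad
\Big|\eta\sum_{t\le s}\ip{\bze_t,\bz_{t-1}}\Big|\le1.
\end{equation}
We work on this event from now on.

\paragraph{The last step.} We have $\eta(\|\bg_s\|_*+1)\le\eta(3B+1)+1/B\le1$. So by (\ref{eq:explicit}), each coordinate of $\bu_{s,I}$ exceeds its average over the anchors by at most $1$. The function $(\theta')^{-1}$ is convex and increasing, and its logarithm is $1$-Lipschitz. Hence $\bz_{s,I}$ is at most $e$ times its average over the anchors. Likewise, $\|\bz_{s,J}\|_2$ exceeds its average over the anchors by at most $1$. Thus $\|\bz_s\|\le eB+1\le3B$, and Lemma~\ref{lem:reg}(a) gives
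\begin{equation}\label{eq:incr}
\sum_{t\le s}\|\bh_t\|^2\le12B\,\En_s.
\end{equation}

\paragraph{From regret to the gap.} Let $\bz$ be positive on $I$ with $\|\bz\|\le6$. Since $\bg_t=S\bz_t-S\bh_t+S\bh_{t-1}+\bze_t$ and $\bh_0=0$, telescoping gives
\begin{align*}
\sum_{t\le s}\ip{\bg_t-S\bz_t,\bz_t-\bz}={}&-\ip{S\bh_s,\bz_s-\bz}+\sum_{t\le s}\ip{S\bh_{t-1},\bh_t}\\
&+\sum_{t\le s}\ip{\bze_t,\bh_t}+\sum_{t\le s}\ip{\bze_t,\bz_{t-1}-\bz}.
\end{align*}
Multiply by $\eta$. By (\ref{eq:params}), (\ref{eq:noise}) and (\ref{eq:incr}), the four terms on the right are bounded in absolute value by, respectively,
\[
4\eta B(3B+6)\le1,\qquad12\eta B\En_s\le\frac{\En_s}4,\qquad
\sqrt{\frac{12\En_s}B}\le\frac{\En_s}4+1,\qquad7.
\]
Lemma~\ref{lem:energy} therefore yields
\[
\eta\sum_{t\le s}\Gap(\bz_t,\bz)+\tfrac12\En_s+D(\bz,\bz_s)\le LH(\bz)+9.
\]
Now take any $\bz\in\Z$ with $\|\bz\|\le5$, and let $\bz^+$ be obtained by adding $1/(NT)$ to each coordinate in $I$. This changes each gap by at most $(3B+1)/T$. By Lemma~\ref{lem:reg}(c), $LH(\bz^+)\le C(\Lambda+\log C_0)^2$. For large $C_0$, it follows that
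\begin{equation}\label{eq:master}
\eta\sum_{t\le s}\Gap(\bz_t,\bz)+\tfrac12\En_s+D(\bz^+,\bz_s)\le LH(\bz^+)+10\le\frac B{100}.
\end{equation}

\paragraph{Conclusion.} For $\bz=\bz^*$, all terms on the left of (\ref{eq:master}) are nonnegative. Hence $\En_s\le B$. By Lemma~\ref{lem:reg}(a), we also get $\|\bz_s-\bz^+\|^2\le12B^2/100$, and so $\|\bz_s\|\le B$. Neither stopping condition holds at time $s$, which means that $s=T$. Finally, divide (\ref{eq:master}) by $\eta T=B/\epsilon$ and use convexity of the gap.\qed

\subsection{Proof of Lemma~\ref{lem:linear}}

Consider inputs of the form $A_0+\sigma\Gamma$, where $\Gamma$ is standard Gaussian. Let $\mu_0$ be the law of the algorithm's randomness and responses. Let $\mu_i$ be the same law after entry $i$ of $A_0$ is shifted by at most $1$. For orthonormalized measurements $M_t$, Gaussian conditioning and the chain rule give
\[
\mathrm{KL}(\mu_0\|\mu_i)\le\frac1{2\sigma^2}\,\E_{\mu_0}\sum_t(M_t)_i^2.
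\]
These bounds sum to at most $q/(2\sigma^2)$. If the matrix has $r$ entries, Pinsker's inequality therefore shows that the average total variation distance between $\mu_0$ and $\mu_i$ is at most $\sqrt{q/(r\sigma^2)}$. We use this with $r\le2N$ and $\sigma=c/\sqrt{\log N}$, so that all noise entries are at most $0.01$ in absolute value with probability $0.99$.

\emph{Rows, for either domain.} Take the $n\times2$ matrix $A_0$ with all entries $1/4$, and shift entry $(l,j)$ to $-1/2$. When the noise is small, the value is at least $0.24$. A correct output then satisfies $w_{3-j}>2w_j$, by row $l$, and $w_1+w_2>0$, by any other row. These imply $w_{3-j}>w_j$. So this event has probability at least $0.66$ under $\mu_{(l,j)}$, while its average probability under $\mu_0$ is at most $1/2$. Hence $q\ge cn\sigma^2$.

\emph{Columns, for the simplex.} Take a single row $A_0=0$ and shift entry $j$ to $1/2$. When the noise is small, a correct output has $w_j>1/2$. These events are disjoint, and the same argument gives $q\ge cd\sigma^2$.

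\emph{Columns, for the ball.} By the row bound, we may assume that $d$ is large. Take the single row $\bxi^\top/(2\sqrt d)$, with $\bxi$ standard Gaussian. Its norm lies in $[0.4,1]$ with probability $0.9$. So the output satisfies $\ip{\bxi,\bw}\ge0.6\sqrt d$ with probability at least $0.6$. Gaussian conditioning gives $\E\ip{\bxi,\bw}^2\le q+1$, and hence $q\ge cd$.\qed

\subsection{Proof of Proposition~\ref{prop:core}}

It suffices to treat deterministic procedures. Each real-linear measurement is the real part of a complex-linear one, and we reveal the latter. Let $V$ be the complex span of the measured directions. Write $G=G_0+G_1$ with $G_0\in V$ and $G_1\in V^\perp$. By Gaussian conditioning, $\E\|G_0\|_F^2\le m/40$. Given the responses, $G_1$ is a complex Gaussian on $V^\perp$ with variance $1/m$ in each direction. Define
\[
\Psi(G)=\log\det(G^*G+\rho^2\Id),\qquad\phi(s)=\E\,\Psi(G_0+e^sG_1).
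\]

\paragraph{Convexity.} Let $Y=\rho(GG^*+\rho^2\Id)^{-1}$, so that $\tr Y=\tr X$. Differentiating twice, and using $\Id-G(G^*G+\rho^2\Id)^{-1}G^*=\rho Y$, gives for all matrices $G,M$
\begin{equation}\label{eq:levi}
\partial_z\partial_{\bar z}\Psi(G+zM)\big|_{z=0}=\tr(M^*YMX)\ge0.
\end{equation}
Thus $z\mapsto\Psi(G_0+zG_1)$ is subharmonic on $\mathbb C$, and its mean over the circle $|z|=e^s$ is convex in $s$. The conditional law of $G_1$ is invariant under multiplication by unit complex numbers. Therefore $\phi$ is convex.

\paragraph{A lower bound on $\phi'(0)$.} By Gram--Schmidt, $m^m|\det G|^2$ is a product of independent Gamma variables of shapes $1,\dots,m$ and unit scale. The expected logarithm of the $j$th is at least $\log j-1$. Hence
\[
\phi(0)\ge\E\log|\det G|^2\ge\log(m!/m^m)-m\ge-2m.
\]
On the other hand, the AM--GM and Jensen inequalities give
\[
\phi(-3)\le m\log\Big(\frac{\E\|G_0+e^{-3}G_1\|_F^2}m+\rho^2\Big)
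\le m\log\Big(\frac1{40}+e^{-6}+\frac1{100}\Big)\le-3m.
\]
By convexity, $\phi'(0)\ge m/3$.

\paragraph{An upper bound on $\phi'(0)$.} Let $(M_a)$ be an orthonormal basis of $V^\perp$. If $z$ is a complex Gaussian of variance $v$, then $\frac d{dv}\E F(z)=\E\,\partial_z\partial_{\bar z}F(z)$. The first two derivatives of $\Psi$ are bounded, so we may apply this identity given the responses, with $v=e^{2s}/m$. By (\ref{eq:levi}),
\begin{equation}\label{eq:heat}
\phi'(0)=\frac2m\,\E\sum_a\tr(M_a^*YM_aX).
\end{equation}
Since $GP$ was measured, $V^\perp$ is contained in the subspace $\{M:MP=0\}$. The form (\ref{eq:levi}) is positive semidefinite, and its trace over that subspace is $\tr Y\cdot\tr((\Id-P)X)$. Consequently,
\[
\E\big[\tr X\cdot\tr((\Id-P)X)\big]\ge m^2/6.
\]

Finally, apply (\ref{eq:heat}) to a procedure that makes no measurements. In that case $\phi(s)=\E\sum_i\log(e^{2s}\sigma_i(G)^2+\rho^2)$, so $\phi'(0)\le2m$. This gives $\E[(\tr X)^2]\le m^2$, and Cauchy--Schwarz completes the proof.\qed

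\subsection{Proof of Lemma~\ref{lem:reduce}}

\paragraph{Typical matrices.} Let $r=\lceil\log m\rceil$. Call $G$ \emph{typical} if its operator norm is at most $5$ and at most $r$ of its singular values are at most $1/m$. The norm condition fails with probability at most $e^{-cm}$.

Suppose the second condition fails, and let $G'$ consist of the first $m-r$ columns of $G$. By a dimension count, $G'$ has a singular value at most $1/m$, so $\tr((G'^*G')^{-1})\ge m^2$. Each diagonal entry of this inverse is the inverse squared distance from a column to the span of the others. It is thus distributed as $m/\xi$, where $\xi$ is Gamma of shape $r+1$. Since $\E\xi^{-r}=1/r!$, the inequalities of Minkowski and Markov bound the failure probability by $1/r!$. For large $m$, the matrix is therefore typical with probability at least $1-m^{-12}$.

Until the last paragraph of the proof, we fix a typical $G$. Let $K$ be the real $4m\times4m$ matrix representing
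\[
\frac15\begin{pmatrix}0&-G^*\\G&0\end{pmatrix}.
\]
It is skew-symmetric, with operator norm at most $1$. So $F=\Id+\kappa K$ has norm at most $2\kappa$, and $F^{-1}$ has norm at most $1$.

\paragraph{One game halves a residual.} Let $\bb\in\R^{4m}$ be a known unit vector. Draw a uniformly random orthogonal matrix $Q$, put $\beta=1/(4\sqrt m)$, and define the linear map
\[
E(\bx,x_0)=\begin{pmatrix}\beta x_0\one+Q(F\bx-x_0\bb)\\ \beta x_0\one-Q(F\bx-x_0\bb)\end{pmatrix}.
\]
We have $E(F^{-1}\bb,1)=\beta\one$. Conversely, if all entries of $E(\bx,x_0)$ are positive, then $x_0>0$ and $\|F\bx/x_0-\bb\|_2\le1/2$.

For the ball, take $A=E/(4\kappa)$. It is admissible and has margin at least $\beta/(4\sqrt2\,\kappa)$.

For the simplex, let $E'(\bx,x_0)=E(2\sqrt m\,\bx,x_0)$. By concentration on the sphere, with probability $0.9$ all entries of $E'$ are at most $C\kappa\sqrt{\log m}$ in absolute value. Take $A=(E',-E')/(C\kappa\sqrt{\log m})$. The difference of the two halves of a point of the simplex ranges over the unit $\ell_1$ ball. This ball contains $\frac12\big(F^{-1}\bb/(2\sqrt m),1\big)$, so the value is at least $\beta/(2C\kappa\sqrt{\log m})$.

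In both cases $A$ has at most $k$ rows and columns and is an affine function of $G$. Its value exceeds $\epsilon$, by the assumption on $\kappa$. Thus $q$ measurements of $G$ give a vector with residual at most $1/2$, with probability at least $1/2$.

\paragraph{Accurate solutions.} A residual can be measured with $4m$ further queries. We repeatedly apply the previous step to the normalized current residual, and keep a correction only if it halves that residual. After $O(\log m)$ attempts, this computes $F^{-1}\bb$ with error at most $m^{-20}\|\bb\|_2$, except with probability $m^{-20}$.

Next, let $\alpha=\kappa/(5m)$. The map
\[
\bx\mapsto F^{-1}\big((1-\alpha)\bx+\alpha\bb\big)
\]
is a contraction with factor $1-\alpha$, and its fixed point is $(\Id+5mK)^{-1}\bb$. We iterate it $O((m/\kappa)\log m)$ times. In complex coordinates, the first block of $(\Id+5mK)^{-1}(\by,0)$ is $(\Id+m^2G^*G)^{-1}\by$. Repeating this $15r$ times lets us apply
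\[
\Pi=(\Id+m^2G^*G)^{-15r}
\]
to each column of an independent standard complex Gaussian matrix $\Omega\in\mathbb C^{m\times2r}$.

All maps involved are nonexpansive, so the errors of the individual solves add up. There are at most $m^2$ solves. With probability $1-o(1)$, we therefore obtain a matrix $\widehat\Omega$ with
\[
\|\widehat\Omega-\Pi\Omega\|_F\le m^{-10}\|\Omega\|_F.
\]
Let $P$ be the projection onto the column space of $\widehat\Omega$, and measure $G$ on a basis of this space. The total number of measurements is $O((q+m)(m/\kappa)\log^4m)$. This count holds for every $G$, since all numbers of repetitions are fixed in advance.

\paragraph{The subspace contains the small singular vectors.} We argue as in the analysis of randomized range finding \cite{HMT}. Let the columns of $U$ be the right singular vectors for the $r$ smallest singular values of $G$. Then $U^*\Omega$ is an $r\times2r$ standard complex Gaussian matrix. The Gamma calculation above shows that its pseudoinverse satisfies $\E\|(U^*\Omega)^+\|_F^2=1$. So with probability $1-o(1)$, both $\|(U^*\Omega)^+\|_F$ and $\|\Omega\|_F$ are at most $m$.

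Consider a right singular vector with singular value at most $m^{-2}$. It is a column $\bv=U\be_j$ of $U$, and $\Pi\bv=\mu\bv$ with $\mu\ge1/2$. Put $\ba=(U^*\Omega)^+\be_j/\mu$, so that $\|\ba\|_2\le2m$ and $\Pi UU^*\Omega\ba=\bv$. On the orthogonal complement of the range of $U$, the norm of $\Pi$ is at most $2^{-15r}\le m^{-10}$. Hence
\[
\|(\Id-P)\bv\|_2\le\|\widehat\Omega\ba-\bv\|_2\le4m^{-8}.
\]
Sum over all right singular vectors $\bv_i$, splitting at $\sigma_i=m^{-2}$. Since $\rho=m^{-5}$,
\[
\tr((\Id-P)X)=\sum_i\frac{\rho\,\|(\Id-P)\bv_i\|_2^2}{\sigma_i^2+\rho^2}
\le m^5\rho+\frac{16r\,m^{-16}}{\rho}\le2.
\]

\paragraph{Averaging over $G$.} The last bound fails with probability $o(1)$, uniformly over typical $G$. We always have $0\le\tr((\Id-P)X)\le\tr X\le m/\rho=m^6$. Using $\E[(\tr X)^2]\le m^2$, we conclude that
\[
\E\big[(\tr((\Id-P)X))^2\big]\le4+o(1)\cdot m^2+m^{-12}\cdot m^{12}<m^2/36
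\]
for large $m$.\qed

\section{Discussion}

In high dimension, solving a game takes $\tilde\Theta(\epsilon^{-2/3})$ matrix-vector products but only $\tilde\Theta(N)$ scalar queries. The lower bound of \cite{KS} thus reflects a need for repeated interaction with the matrix, while most of the numbers returned by those products are unnecessary. Our algorithm pays for its savings with many rounds of adaptivity. It would be interesting to attain the optimal number of scalars in $\tilde O(\epsilon^{-2/3})$ rounds.

Our bounds leave one polynomial gap. If $k=\min\{n,d\}$ is much smaller than $N$ and $\epsilon<N^{-1/2}$, the upper bound has a term $\sqrt N/\epsilon$, while the lower bound has $\min\{k^2,\sqrt k/\epsilon\}$. We have not optimized the logarithmic factors, and we do not know the complexity for deterministic algorithms.

Finally, our results concern queries and communication, and do not by themselves reduce the running time for an explicitly stored matrix. Lemma~\ref{lem:energy}, however, holds for any sequence of losses and uses no special property of the regularizer. It may be useful in other settings where the main cost of mirror descent is keeping its iterates up to date.

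\end{document}
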